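# Deep local minima of diameter on every closed 4-manifold, and the unrecognizability of the 4-sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nabutovsky and Weinberger proved that on every closed manifold of dimension at least five, the diameter functional on metrics with $|\sec|\le1$ has many local minima whose depth exceeds any computable function. They conjectured the same in dimension four. We prove this for every closed smooth 4-manifold, with a doubly exponential number of minima. The main step is the construction of a smooth 2-knot whose group has unsolvable word problem. It follows that no algorithm recognizes the 4-sphere.

## 1. Introduction

Manifolds are closed, connected and smooth unless stated otherwise. As in [NW], let $R_1(M)$ be the Gromov–Hausdorff closure, among metric spaces homeomorphic to $M$, of the Riemannian structures on $M$ with $|\sec|\le1$. Its points are $C^{1,\alpha}$ Riemannian structures. Volume is continuous and positive on it.

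### Previous results

For $\dim M=n\ge5$, Theorems A and B of [NW] give $\exp(cx^n)$ local minima of diameter on $R_1(M)$ with value at most $x$. These cannot be joined below the level $\Phi(x)$, where $\Phi$ is any prescribed computable function and $x$ is large. Weinberger [W, p. 128] improved the count to $\exp\exp(cx)$.

Nabutovsky and Weinberger observed that their theorems fail in dimensions 2 and 3, and conjectured that they hold for all 4-manifolds. They indicated a proof when $M$ has a summand of nonzero simplicial volume and sufficiently many $S^2\times S^2$ summands. The best general result in dimension four is due to Lishak and Nabutovsky [LN, Theorem A.2]. It gives $\exp\exp(cx)$ minima under two restrictions: $\chi(M)\ne0$, and $\Phi$ is a tower of exponentials of fixed height.

The obstacle to arbitrary computable depth is the recognition problem for $S^4$, listed as open in [KLR]. That paper shows that $\#_9(S^2\times S^2)$ is smoothly unrecognizable and $\#_7(S^2\times S^2)$ is topologically unrecognizable. It also reports a result of Gordon for $\#_8(S^2\times S^2)$ in both categories.

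### New results

We remove both restrictions in [LN]. For $\dim M=4$ and $\nu\in R_1(M)$ put
$$r(\nu)=E\,\min(1,\operatorname{vol}\nu)\,e^{-3\operatorname{diam}\nu},$$
where $E>0$ is an absolute constant fixed in §6. A *jump* is a pair $\nu,\nu'$ with $d_{GH}(\nu,\nu')\le\min(r(\nu),r(\nu'))$. A *$D$-basin* is an equivalence class in $\{\operatorname{diam}\le D\}\subset R_1(M)$ under finite chains of jumps within this set. Basins are open in the sublevel set, so they are unions of its connected components.

**Theorem 1.** *There is an absolute constant $c>0$ with the following property. Let $M$ be any 4-manifold, and let $\Phi:\mathbb N\to\mathbb N$ be increasing and computable, with $\Phi(x)>x$. For all sufficiently large $x$, at least $\exp\exp(cx)$ distinct $\Phi(x)$-basins in $R_1(M)$ are compact and have minimum diameter in $[cx,x]$.*

*In particular, diameter has at least $\exp\exp(cx)$ local minima on $R_1(M)$ with values in $[cx,x]$. No path or chain of jumps in $\{\operatorname{diam}\le\Phi(x)\}$ joins one of them to another, or to a structure of smaller diameter.*

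If $\chi(M)\neq0$, for example if $M=S^4$, the Gauss–Bonnet formula bounds volume below by an absolute constant. Theorem 1 then contains the full four-dimensional statements of Theorems A and B of [NW], with a larger count. If $\chi(M)=0$, volume is bounded away from zero on each of our basins, but we do not prove the uniform bound in part (iii) of their Theorem A. This is why volume appears in $r(\nu)$.

Theorem 1 rests on the next two results.

**Theorem 2.** *There is a computable family of smooth homology 4-spheres $\Sigma_\alpha$, each either diffeomorphic to $S^4$ or not simply connected, for which no algorithm decides which case holds. Consequently, for no 4-manifold $M$ is there an algorithm deciding whether a given 4-manifold is diffeomorphic to $M$. The same holds for homeomorphism and homotopy equivalence.*

**Theorem 3.** *There is a smooth 2-sphere in the standard $S^4$ whose knot group has unsolvable word problem.*

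Theorem 3 answers a question of González-Acuña, Gordon and Simon [GGS].

### Sources of the ideas

The central point is that one knot-group relation can imply arbitrarily many commutation relations. Extracting relations one at a time is inspired by Kanenobu's argument for sums of twist-spun knots [K2]; see also [JKRS]. We also use his satellite construction [K1], Mihailova's fibre products [Mi], and an analogue of Higman's argument for joins of benign subgroups [H]. The final amalgam resembles those in [GGS, §4] and [Bri]. The passage to geometry uses the effective nets of [NW].

## 2. Towers of groups and 2-knots

Let $D_\infty=\langle a,b\mid a^2,b^2\rangle$ and $t=ab$. Starting from $A_0=H_0=D_\infty$, define for $l=1,\dots,m$
$$A_l=\langle A_{l-1},c_l\mid c_l^3=1,\ \tau_lc_l\tau_l^{-1}=c_l^{-1}\rangle,$$
$$H_l=\langle H_{l-1},c_l\mid c_l^3=1,\ \tau_lc_l\tau_l^{-1}=c_l^{-1},\ [c_l,g_l]=1\rangle .$$
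Here $\tau_l$ and $g_l=k_lbk_l^{-1}$ are words in the earlier generators. We say that $c_l$ is *adjoined along* $(\tau_l,g_l)$. Let $\epsilon$ be the retraction onto $D_\infty$ that kills all $c_l$.

We call these data a **tower** if $\epsilon(g_l)=b$ for all $l$, and there are positive integers $e_l$, with $2e_{l-1}\mid e_l$ for $l\ge2$, such that
$$\text{some odd power of }\tau_l\text{ equals }t^{e_l}\text{ in }A_{l-1}.\tag{1}$$
It is important that (1) holds in $A_{l-1}$, and not only in $H_{l-1}$. It implies that, in $A_l$, the element $t^{e_l}$ inverts $c_l$ by conjugation and commutes with $c_1,\dots,c_{l-1}$.

We call $2e_m$ the *period*. Call a word even or odd according to its number of letters $a^{\pm1},b^{\pm1}$. Then $t^{2e_m}$ commutes with even words and is inverted by odd words.

If $\epsilon(\tau)$ is a nontrivial power of $t$, the group $\langle\epsilon(\tau),b\rangle$ has a character sending $\epsilon(\tau)\mapsto-1$ and $b\mapsto1$. Write $\chi_\tau$ for its pullback under $\epsilon$. With $B_l=\langle\tau_l,g_l\rangle\le H_{l-1}$ acting on $\langle c_l\rangle=\mathbb Z/3$ by $\chi_{\tau_l}$, we have
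$$H_l=H_{l-1}*_{B_l}\bigl(\langle c_l\rangle\rtimes B_l\bigr).$$
So $H_{l-1}$ embeds in $H_l$. By the normal form theorem, every subgroup $P\le H_{l-1}$ satisfies
$$\langle P,c_l\rangle=P*_{P\cap B_l}\bigl(\langle c_l\rangle\rtimes(P\cap B_l)\bigr).\tag{2}$$

**Lemma 4.** *In any group, suppose that $c^3=1$, that $\sigma$ inverts $c$, and that $g$ and $h$ both invert $\sigma$. Then $h=cgc^{-1}$ if and only if $[c,g]=1$ and $h=g$.*

*Proof.* Suppose $h=cgc^{-1}$. Then $g$ inverts $c^{-1}\sigma c=c\sigma$. Hence
$$(gcg^{-1})\sigma^{-1}=(c\sigma)^{-1}=c\sigma^{-1}.$$
So $g$ commutes with $c$, and $h=g$. The converse is immediate. ∎

A *2-link* is a smoothly embedded disjoint union of 2-spheres in the standard $S^4$. Its group $\pi\mathcal L$ is the fundamental group of the complement. We use three standard facts.

**Spinning** [Z]. The spun trefoil has the trefoil group $\mathcal T$, with the same meridian. The 2-twist-spun trefoil has group $\langle\tau,c\mid c^3=1,\ \tau c\tau^{-1}=c^{-1}\rangle$ and meridian $\tau$. The group of the 3-twist-spun trefoil has commutator subgroup $Q_8$, so it contains an element of order two.

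**Satellites** [K1]. Let $\mathcal L$ be a 2-link, let $\gamma\in\pi\mathcal L$, and let $K'$ be a 2-knot with meridian $\mu'$. Represent $\gamma$ by an embedded circle missing $\mathcal L$. Its exterior in $S^4$ is $S^2\times D^2$. Identify this exterior with a tubular neighbourhood of $K'$. The image of $\mathcal L$ is a 2-link in the standard $S^4$. By van Kampen's theorem its group is
$$\langle\pi\mathcal L*\pi K'\mid\gamma=\mu'\rangle,$$
and its meridians are those of $\mathcal L$.

**Fusion** (see [Bo]). Let $a,b$ be meridians of different components of $\mathcal L$, and let $w\in\pi\mathcal L$. Joining these components by a tube along a suitable arc gives a 2-link with group $\langle\pi\mathcal L\mid a=wbw^{-1}\rangle$.

**Proposition 5.** *For every tower there is a 2-knot $K$, with group $\pi$ and meridian $\mu$, such that $H_m$ embeds in $[\pi,\pi]$. If $w\in H_m$ has infinite order, then $\mu$ and $w$ freely generate a free group.*

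*Proof.* Start with the two-component unlink, whose group is free on meridians $a,b$. Take a satellite along $t=ab$ with the spun trefoil. Let $\lambda\in\mathcal T$ be the trefoil longitude; it commutes with $t$. Next take satellites along $\tau_1,\dots,\tau_m$, in this order, with 2-twist-spun trefoils. These introduce $c_1,\dots,c_m$.

Put
$$w_0=\lambda,\qquad w_l=w_{l-1}k_l^{-1}c_lk_l .$$
Fuse the two components by the relation $a=w_mbw_m^{-1}$, obtaining a 2-knot $K_2$. Let $\Gamma=\pi K_2/\langle\!\langle a^2\rangle\!\rangle$. Since $b$ is conjugate to $a$,
$$\Gamma=\langle\hat A\mid a=w_mbw_m^{-1}\rangle,\qquad \hat A=\langle A_m*\mathcal T\mid t=\text{meridian}\rangle .$$

The relation $a=w_lbw_l^{-1}$ can be written
$$h_l=c_lg_lc_l^{-1},\qquad\text{where } h_l=k_lw_{l-1}^{-1}\,a\,w_{l-1}k_l^{-1}.$$
In $\hat A$, the element $\sigma=t^{e_l}$ inverts $c_l$. It commutes with $\lambda,c_1,\dots,c_{l-1}$ and is inverted by $a$ and $b$. Therefore $g_l$ and $h_l$ invert it. By Lemma 4, in any quotient of $\hat A$,
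$$a=w_lbw_l^{-1}\iff [c_l,g_l]=1\ \text{ and }\ a=w_{l-1}bw_{l-1}^{-1}.$$
Applying this for $l=m,\dots,1$ gives
$$\Gamma=\langle H_m*\mathcal T\mid t=\text{meridian},\ a=\lambda b\lambda^{-1}\rangle .$$

Let $\langle\lambda\rangle=\mathbb Z$ act on $D_\infty$ by $t\mapsto t$, $b\mapsto a$. The subgroup $\langle t,\lambda\rangle$ is $\mathbb Z^2$ both in $D_\infty\rtimes\langle\lambda\rangle$ and in $\mathcal T$. Thus
$$\Gamma=H_m*_{D_\infty}\Bigl((D_\infty\rtimes\langle\lambda\rangle)*_{\mathbb Z^2}\mathcal T\Bigr),$$
and $H_m$ embeds in $\Gamma$.

Finally let $K_1$ be the 3-twist-spun trefoil, and let $\iota\in\pi K_1$ have order two. Apply the satellite construction with $\mathcal L=K_1$, $\gamma=\iota$ and $K'=K_2$. The resulting 2-knot $K$ has group
$$\pi=\langle\pi K_1*\pi K_2\mid\iota=a\rangle=\pi K_1*_{\mathbb Z/2}\Gamma,$$
and its meridian $\mu$ lies in $\pi K_1$.

The group $H_m$ is generated by torsion elements and $\pi^{ab}=\mathbb Z$, so $H_m\le[\pi,\pi]$. If $w\in H_m$ has infinite order, then $\langle\mu\rangle$ and $\langle w\rangle$ lie in different factors and meet $\mathbb Z/2$ trivially. They therefore generate their free product. ∎

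## 3. A tower with unsolvable word problem

Fix a Turing machine $\mathsf U$ on binary strings that halts on $1^e0\beta$ exactly when program number $e$ halts on $\beta$.

**Proposition 6.** *There are a tower, with $H_m\supset F_2\times F_2$, and words $w_\alpha$ of length $O(|\alpha|+1)$, computable from the binary string $\alpha$, with the following property. If $\mathsf U$ halts on $\alpha$, then $w_\alpha=1$ in $H_m$. Otherwise $w_\alpha$ has infinite order.*

Together with Proposition 5, this proves Theorem 3. We first build a product of free groups, then encode halting as membership in a subgroup, and finally construct an element that detects this membership by commutation.

### 3.1. A product of free groups

Adjoin $c_1$ along $(t^5,b)$, with $e_1=5$. Put
$$g_2=(tc_1t^{-1})\,b\,(tc_1t^{-1})^{-1}.$$
Adjoin $c_2$ along $(t^{14},g_2)$, with $e_2=70$. The period is now $140$. In $H_2$ define
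$$v=t^{10}c_2t^{-10},\qquad g=vg_2v^{-1},\qquad\theta=t^4,\qquad\varphi=\theta^7,\qquad\psi=\theta^5 .$$
Let $\Lambda=\langle\theta,g\rangle$. Its subgroup $Z=\langle\theta^{35}\rangle$ is normal.

The element $c_2$ commutes with $\varphi=t^{28}$ and with $g_2$. The element $t^{10}$ commutes with all even elements of $H_1$. So $v$ commutes with $\varphi$ and with $g_2\varphi g_2$, whence
$$g\varphi g=g_2\varphi g_2 .$$
This even element of $H_1$ commutes with $\psi=t^{20}$. Using also $[\varphi,\psi]=1$ and conjugating by $g$, we see that
$$U=\langle\varphi,g\varphi g\rangle\quad\text{and}\quad U'=\langle\psi,g\psi g\rangle$$
commute with each other.

We claim that $U/Z=\mathbb Z/5*\mathbb Z/5$ and $U'/Z=\mathbb Z/7*\mathbb Z/7$. Take an alternating word in powers of $\varphi$ and $g_2\varphi g_2$, with exponents prime to $5$, and substitute
$$g_2=tc_1(t^{-2}b)c_1^{-1}t^{-1}.$$
The syllables between successive letters $c_1^{\pm1}$ are $t^{-2}b$ or $t^{28j}$ with $5\nmid j$. None lies in $B_1=\langle t^5,b\rangle$. By normal forms, the word is not in $Z$.

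For $U'$, substitute $g=t^{10}c_2(t^{-10}g_2t^{10})c_2^{-1}t^{-10}$. The intervening syllables have $\epsilon$-images $t^{-20}b$ or $t^{20j}$ with $7\nmid j$. None lies in $\epsilon(B_2)=\langle t^{14},b\rangle$. This proves the claim.

Both free products have trivial centre. Hence $\Lambda/Z=(U/Z\times U'/Z)\rtimes\langle g\rangle$. This is a subgroup of index two in
$$\Theta_5\times\Theta_7,\qquad\Theta_5=\langle\varphi,\gamma\mid\varphi^5,\gamma^2\rangle,\quad\Theta_7=\langle\psi,\gamma'\mid\psi^7,\gamma'^2\rangle,$$
with $g$ corresponding to $(\gamma,\gamma')$.

Let $L=\Lambda\cap\ker\epsilon$. As $\epsilon$ is injective on $Z$, the group $L$ maps isomorphically onto the kernel of $\Lambda/Z\to\epsilon(\Lambda)/\epsilon(Z)$. Thus $L=L_5\times L_7$, where $L_p$ is the kernel of the natural map from $\Theta_p$ to the dihedral group of order $2p$.

Write $\Lambda_k=\langle\theta^k,g\rangle$. Then
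$$L\rtimes\langle g\rangle\le\Lambda_k\qquad\text{whenever }\gcd(k,35)=1.\tag{3}$$
Indeed $\Lambda=\Lambda_kZ$. If $u=u'z\in L$ with $u'\in\Lambda_k$ and $z\in Z$, applying $\epsilon$ shows that $z\in\langle\theta^{35k}\rangle\le\Lambda_k$.

For every $n\geq1$ there are $L_5$-conjugates $\gamma_0,\dots,\gamma_n$ of $\gamma$ with
$$\langle\varphi,\gamma_0,\dots,\gamma_n\rangle=\langle\varphi\rangle*\langle\gamma_0\rangle*\dots*\langle\gamma_n\rangle\le\Theta_5.\tag{4}$$
To see this, use the Bass–Serre tree of $\Theta_5$. Choose $n+1$ disjoint half-trees inside one branch at the vertex fixed by $\varphi$. Since $L_5$ has finite index, each contains an $L_5$-translate of the vertex fixed by $\gamma$. The resulting $n+2$ vertices are all leaves of their convex hull. Edge stabilizers are trivial, so ping-pong gives (4).

Choose $\gamma'_0,\dots,\gamma'_n\in\Theta_7$ in the same way. The elements $\xi_j=\gamma_j\gamma_0$, $1\le j\le n$, freely generate a subgroup $F\le L_5$. We identify it with the corresponding subgroup of $L_7$, so that $F\times F\le L$. Let $s_0$ be the $L$-conjugate of $g$ that maps to $(\gamma_0,\gamma_0')$. It inverts every $\xi_j$ in both factors.

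### 3.2. Encoding the halting problem

By the Boone–Britton construction [R, Chapter 12], there are a finitely presented group $G_0$ and computable words $f_\alpha$ of length $O(|\alpha|+1)$ such that $f_\alpha=1$ exactly when $\mathsf U$ halts on $\alpha$.

Amalgamate a dihedral group along each cyclic subgroup generated by a generator of $G_0$, so that this generator becomes a product of two involutions. Then take a free product with $\langle z_n\rangle=\mathbb Z/2$. We obtain a finite presentation
$$G=\langle z_1,\dots,z_n\mid z_j^2\ (1\le j\le n),\ r\ (r\in\mathcal R)\rangle\supset G_0 .$$
Regard $f_\alpha$ as a word in the $z_j$. In $G$ we have $[f_\alpha,z_n]=1$ if and only if $f_\alpha=1$.

Use this $n$ in §3.1 and put $x_j=\xi_j^6$. For a word $r$ in the $z_j$, let $r(x)$ be the same word in the $x_j$, and let $\bar r(x)$ be that word read backwards. List the following elements of $F\times F$ as $h_1,\dots,h_q$:
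$$(\xi_j,\xi_j),\qquad(\xi_j,\xi_j^{-1}),\qquad(\xi_j,\ \xi_j^3r(x))\qquad(1\le j\le n,\ r\in\mathcal R).$$
Put $s_i=h_i^{-1}s_0h_i$ and $m_i=s_0s_i$. Since $s_0h_i^{-1}s_0$ is $h_i$ read backwards, the elements $m_i$ are
$$(\xi_j^2,\xi_j^2),\qquad(\xi_j^2,\xi_j^{-2}),\qquad(\xi_j^2,\ \bar r(x)\,x_j\,r(x)).\tag{5}$$
Define
$$T=\langle\theta,s_0,\dots,s_q\rangle\le\Lambda,\qquad u_\alpha=(1,[f_\alpha(x),x_n])\in L .$$

**Lemma 7.** *If $\mathsf U$ halts on $\alpha$, then $u_\alpha\in\langle m_1^3,\dots,m_q^3\rangle$. Otherwise $u_\alpha\notin T$.*

*Proof.* The group $\langle m_i^3\rangle$ contains every $(x_j,x_j)$. So the set $R$ of elements $f\in\langle x_1,\dots,x_n\rangle$ with $(1,f)\in\langle m_i^3\rangle$ is a normal subgroup of $\langle x_1,\dots,x_n\rangle$. It contains $x_j^2$ and $x_j^{-1}(\bar r(x)x_jr(x))^3$.

Modulo $R$, the $x_j$ have square one, so $\bar r(x)=r(x)^{-1}$ and the element $\bar r(x)x_jr(x)$ equals its cube. Hence each $r(x)$ is central modulo $R$. If $f_\alpha=1$ in $G$, then $f_\alpha(x)$ is central modulo $R$. This proves the first assertion.

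For the second, map $T$ to $\Theta_5\times\Theta_7$ and apply the retractions supplied by (4) that kill $\varphi$ and $\psi$. They fix $F\times F$ and send $T$ onto $\langle m_i\rangle\rtimes\langle s_0\rangle$. Therefore
$$T\cap(F\times F)=\langle m_1,\dots,m_q\rangle .$$
Map the free group $\langle\xi_1^2,\dots,\xi_n^2\rangle$ to $G$ by $\xi_j^2\mapsto z_j$. Then $x_j\mapsto z_j$, and the two coordinates of every element in (5) have equal images. So $u_\alpha\in T$ implies $[f_\alpha,z_n]=1$, and hence $f_\alpha=1$. ∎

### 3.3. Detecting the subgroup

**Lemma 8.** *For each $i=0,\dots,q$, the tower of §3.1 extends to a tower of period $140k$, for some $k$ prime to $35$, with a word $y$ satisfying the following. Here $A$ and $H$ denote the top groups of the tower.*

1. *In $A$, we have $y^3=1$ and $[y,\theta^k]=1$.*
2. *In $H$, the element $y$ has order three and $\langle\Lambda_k,y\rangle=\Lambda_k*_J(J\times\langle y\rangle)$, where*
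$$\langle s_0,m_1^3,\dots,m_i^3\rangle\le J\le T\cap\Lambda_k .$$

*Proof.* For $i=0$, adjoin $y$ along $(\theta,s_0)$. Condition (1) holds because $\theta^{35}=t^{140}$. Take $k=2$ and $J=\Lambda_2\cap\langle\theta,s_0\rangle$. The character $\chi_\theta$ is trivial on $\Lambda_2$, so (2) and (3) give the assertion.

Suppose $y,k,J$ have been constructed for $i-1$. We adjoin two more generators.

First adjoin $y'$ along $(\tau',s_i)$, where $\tau'=\theta^ky$. Condition (1) holds because $\tau'^{105}=t^{420k}$. The period becomes $840k$.

In the new group $A$, the element $y'$ commutes with $\tau'^4=\theta^{4k}y$. Thus $\tau''=\theta^{4k}yy'$ satisfies
$$\tau''^{\,j}=\theta^{4kj}y^jy'^j\qquad(j\in\mathbb Z).\tag{6}$$
In particular $\tau''^{105}=t^{1680k}$. So we may adjoin $y''$ along $(\tau'',g)$. The period becomes $140\cdot24k$.

Set
$$\tilde k=24k,\qquad\tilde y=y^{-1}y''y,\qquad S=\langle\tau'',g\rangle\le H,\qquad\tilde J=\Lambda_{24k}\cap y^{-1}Sy .$$
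Both $y$ and $y''$ commute in $A$ with $\tau''^6=\theta^{24k}$. This gives assertion 1 for $\tilde y$.

Apply (2) to $P=y\Lambda_{24k}y^{-1}$, on which $\chi_{\tau''}$ is trivial. After conjugating back, we obtain
$$\langle\Lambda_{24k},\tilde y\rangle=\Lambda_{24k}*_{\tilde J}(\tilde J\times\langle\tilde y\rangle).$$
It remains to prove the two bounds for $\tilde J$.

*Lower bound.* Since $\tau''^3=\theta^{12k}$, equation (3) gives $L\rtimes\langle g\rangle\le\Lambda_{24k}\le S$. The elements $s_0,m_1^3,\dots,m_{i-1}^3$ commute with $y$, so they lie in $\tilde J$.

Let $\zeta=\theta^{280k}\in Z$. It commutes with $y$ and is inverted by $s_0$ and $s_i$. By (6), $\tau''^{70}=\zeta yy'$. Since $y'$ commutes with $s_i$,
$$S\ni\tau''^{70}s_i\tau''^{-70}=y\,\zeta^2s_i\,y^{-1}.$$
Hence $y^{-1}Sy$ contains $(s_0\zeta^2s_i)^3=\zeta^{-6}m_i^3$. It also contains $\zeta^3$, which is a power of $\theta^{12k}$. Therefore $m_i^3\in\tilde J$.

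*Upper bound.* Let $V=\mathbb F_3[\Lambda/T]$, and let $\delta\in V$ be the base coset. Let $V'$ be $V$ with its $\Lambda_k$-action twisted by $\chi=\chi_{\theta^k}$. Define
$$\rho:\langle\Lambda_k,y,y'\rangle\longrightarrow(V\oplus V')\rtimes\Lambda_k$$
to be the identity on $\Lambda_k$, with $\rho(y)=(\delta,0)$ and $\rho(y')=(0,\delta)$.

We check that $\rho$ is well defined. On $\langle\Lambda_k,y\rangle$ this follows from assertion 2 for $i-1$, since $J\le T$ fixes $\delta$. That subgroup contains $\tau'$ and $s_i$. By (2), only the three defining relations of $y'$ remain to be checked. They hold because $\theta^k$ and $s_i$ lie in $T$, while $\chi(\theta^k)=-1$ and $\chi(s_i)=1$.

The diagonal $\Delta\subset V\oplus V'$ is invariant under $\ker\chi$. We have $\rho(\tau'')=\theta^{4k}(\delta,\delta)$ and $g\in\ker\chi$. So $\rho(S)\le\Delta\rtimes\ker\chi$.

If $f\in\tilde J$, then $yfy^{-1}\in S$, and
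$$\rho(yfy^{-1})=(\delta-f\delta,\,0)\,f .$$
This forces $f\delta=\delta$, that is, $f\in T$. ∎

*Proof of Proposition 6.* Take $i=q$ in Lemma 8 and put $w_\alpha=[u_\alpha,y]$. Its length is $O(|\alpha|+1)$.

If $\mathsf U$ halts on $\alpha$, Lemma 7 gives $u_\alpha\in J$, so $w_\alpha=1$. Otherwise $u_\alpha\in\Lambda_k\setminus J$. Then $w_\alpha$ is cyclically reduced of length four in $\Lambda_k*_J(J\times\langle y\rangle)$, so it has infinite order. Finally, $F\times F\le H_2$ contains $F_2\times F_2$. ∎

## 4. Proof of Theorem 2

Let $K,\pi,\mu,w_\alpha$ be given by Propositions 5 and 6. Let $X$ be the result of surgery on $K\subset S^4$. Then $\pi_1X=\pi$ and $\chi(X)=0$. The reverse surgery, on a circle representing $\mu$, returns the standard $S^4$.

The trace of this surgery is $S^4\times I$ with a 3-handle attached, so it is spin. Give $X$ the induced spin structure. A circle in a spin 4-manifold has exactly one framing for which the spin structure extends over the trace of surgery. We always use this framing. It is preserved by isotopies.

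Let $Y=X\#X$. Write $\pi_1Y=\pi*\pi'$, with primes denoting the second copy. Let $\Sigma_\alpha$ be obtained from $Y$ by surgery on disjoint circles representing
$$\mu^{-1}w'_\alpha\qquad\text{and}\qquad\mu'^{-1}w_\alpha .$$
Since $w_\alpha\in[\pi,\pi]$, we have $H_1(\Sigma_\alpha)=0$. Also $\chi(\Sigma_\alpha)=-2+4=2$. Thus $\Sigma_\alpha$ is a homology sphere. The construction is effective because $Y$ is fixed; §5 describes it explicitly.

Suppose $\mathsf U$ halts on $\alpha$. The two circles are then homotopic in $Y$ to the two standard surgery circles, up to orientation. Homotopic links of circles in a 4-manifold are isotopic. Hence
$$\Sigma_\alpha\cong S^4\#S^4=S^4 .$$

Suppose $\mathsf U$ does not halt on $\alpha$. Then $\langle\mu,w_\alpha\rangle$ and $\langle w'_\alpha,\mu'\rangle$ are free of rank two, and
$$\pi_1\Sigma_\alpha=\pi*_{F_2}\pi'\ \supset\ F_2\times F_2 .\tag{7}$$

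The halting problem for $\mathsf U$ is unsolvable, which proves the first assertion. For general $M$, use $M\#\Sigma_\alpha$. In the halting case it is diffeomorphic to $M$. Otherwise its fundamental group has larger rank than $\pi_1M$, by Grushko's theorem. ∎

## 5. Metrics of logarithmic diameter

**Lemma 9.** *Fix a 4-manifold $M$. From $\alpha$ and $n\ge1$ one can compute a smooth metric on $M\#n\Sigma_\alpha$ with $|\sec|\le1$ and*
$$\operatorname{diam}\le C\log_2(|\alpha|+n+1)+C(M),$$
*where $C$ is an absolute constant.*

*Proof.* We first treat $\Sigma_\alpha$. All fixed data below are chosen computable, together with their derivatives.

Let $W\subset Y$ be the boundary of a regular neighbourhood of a wedge of circles generating $\pi_1Y$. The 3-manifold $W$ contains a handlebody carrying these generators. Fix a metric $h_W$ in which the handlebody is isometric to a union of Euclidean unit cubes. Fix a smooth function $s$ on $Y$ with zero set $W$, and a metric $h$ on $Y$ equal to $h_W+ds^2$ near $W$. Arrange that $s\equiv1$ on some nonempty open set $O$.

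Let $\ell=O(|\alpha|+2)$ be the total length of the two surgery words. Represent them in the handlebody by disjoint embedded polygons in a cubic lattice of mesh $\varepsilon\asymp1/\ell$. To do so, run parallel strands through the handles, and make each connection in the central cube in its own horizontal layer. The polygons have $O(\ell^2)$ edges. Round their corners by a fixed rule.

Consider
$$h_\varepsilon=\varrho^{-2}h,\qquad\varrho=\sqrt{s^2+\varepsilon^2}.$$
The quantities $\varrho$, $|\nabla\varrho|$ and $\varrho|\nabla^2\varrho|$ are bounded independently of $\varepsilon$. By the conformal change formula, so is the curvature of $h_\varepsilon$. Crossing a fixed collar of $W$ in the $s$-direction takes length $O(\log\ell)$. The two components outside this collar have bounded diameter.

Near the polygons, after rescaling coordinates by $\varepsilon$, the lattice has mesh one and the metric is $(dx^2+ds^2)/(1+s^2)$. So the circles and their tubes of a fixed small radius are assembled from a fixed finite list of local models. Both framings can be obtained from such a list, by inserting or omitting one twist. The spin framing can be computed, since the given spin structure differs from that of the flat coordinates by a fixed mod 2 cohomology class.

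Using a fixed cutoff, change the metric in each punctured tube so that it ends in a product $S^1_b\times S^2\times[0,1]$. Here the circle has length $b$, the number of edges of the polygon. Glue in $D_b\times S^2$, where $D_b$ is a hyperbolic disc with a collar making it cylindrical near its boundary, of length $b$. This disc has bounded curvature and radius $O(\log b)$. We obtain a metric on $\Sigma_\alpha$ with bounded curvature and diameter $O(\log\ell)$.

On $O$, the metrics $h_\varepsilon$ are uniformly controlled. Using three fixed balls in $O$, join $n$ copies of $\Sigma_\alpha$ along a balanced binary tree. Passing between these balls within one copy costs bounded length, so the diameter is $O(\log\ell+\log n)$.

At the root attach $M$, with a fixed metric that has $|\sec|\le1$ and contains a flat unit ball. Finally rescale by an absolute constant. ∎

## 6. Noncollapsing and finite certificates

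For a Riemannian 4-manifold $N$ put $i(N)=\min(1,\operatorname{inj}N)$. We use the following known results, with rational absolute constants $c_0,\eta,\kappa\in(0,1)$ and an integer $C_2$. They apply to $C^2$ metrics by approximation.

**(G1) Cheeger's inequality** [HK]. If $|\sec_N|\le1$, then $i(N)\ge c_0\min(1,\operatorname{vol}N)e^{-3\operatorname{diam}N}$.

**(G2) Stability.** Suppose $N,N'$ have $|\sec|\le3$ and $d_{GH}(N,N')\le\eta\,i(N)$. Then they are diffeomorphic, their volumes differ by a factor at most $2$, and $i(N')\ge\kappa\,i(N)$.

Indeed, after rescaling to $i(N)=1$, volume convergence [C] and the estimate of [CGT] bound the injectivity radius of $N'$ below. Gromov's rigidity theorem [G2, Chapter 8] then gives an almost isometric diffeomorphism.

**(G3) Effective nets** [NW, §4]. Given positive rationals $D,v,\delta$, one can compute a finite set $\operatorname{Net}(D,v,\delta)$ of 4-manifolds with $C^2$ semialgebraic metrics satisfying $|\sec|\le3$ and $\operatorname{diam}\le D+2$. Every 4-manifold with $|\sec|\le1$, $\operatorname{diam}\le D$ and $\operatorname{vol}\ge v$ is within distance $\delta$ of one of them. (In [NW] the accuracy is an explicit function tending to zero with $v$. Decreasing $v$ gives any prescribed $\delta$.)

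**(G4) Generators** [G1]. If $|\sec_N|\le3$, then $\pi_1N$ has rank at most $2^{C_2(\operatorname{diam}N+1)}$.

**(G5) Collapse** [F1, Theorem 10.1], [CFG]. Suppose 4-manifolds with bounded curvature and diameter converge to a lower-dimensional space. Then their orthonormal frame bundles eventually fibre $O(4)$-equivariantly, with infranilmanifold fibres, over a closed manifold $\mathcal Y$. The limit space is $\mathcal Y/O(4)$. If it has dimension three, the fibres are circles and the isotropy groups on $\mathcal Y$ are finite; see [F2, Proposition 11.5] and [Ro].

Fix the constant in the definition of jumps to be $E=c_0\kappa\eta/4$.

**Lemma 10.** *Let $N$ be a 4-manifold with $F_2\times F_2\le\pi_1N$. For each $D$, the metrics on $N$ with $|\sec|\le3$ and $\operatorname{diam}\le D$ have volume bounded away from zero.*

*Proof.* Suppose not. Passing to a double cover, assume that $N$ is oriented; its group still contains $F_2\times F_2$. Apply (G5) to a convergent collapsing sequence. Let $\mathcal F$ be the oriented frame bundle, and replace $\mathcal Y$ by the component under $\mathcal F$.

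The group $\pi_1\mathcal F$ is a central extension of $\pi_1N$ by a group of order at most two. Squares of lifts of the four generators therefore generate a copy of $F_2\times F_2$ in $\pi_1\mathcal F$. The kernel of $\pi_1\mathcal F\to\pi_1\mathcal Y$ is virtually nilpotent, and $F_2\times F_2$ has no nontrivial virtually nilpotent normal subgroup. Hence $F_2\times F_2\le\pi_1\mathcal Y$.

The $SO(4)$-action lifts to a $\mathrm{Spin}(4)$-action on the universal cover $\widetilde{\mathcal Y}$, commuting with deck transformations. The orbit space $Q=\widetilde{\mathcal Y}/\mathrm{Spin}(4)$ is simply connected [Bre, II.6] and has dimension at most three.

The space $Q$ is a topological manifold, possibly noncompact or with boundary. In dimension at most two, this holds for every smooth action of a compact Lie group [Bre, IV.4]. In dimension three the isotropy groups are finite. They preserve the orientations of the slices, because $\widetilde{\mathcal Y}$ is orientable and $\mathrm{Spin}(4)$ is connected. The quotient of $\mathbb R^3$ by a finite rotation group is homeomorphic to $\mathbb R^3$.

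Since $\mathrm{Spin}(4)$ is compact, $\pi_1\mathcal Y$ acts properly on $Q$. Its torsion-free subgroup $F_2\times F_2$ acts freely. So $F_2\times F_2$ is the fundamental group of a manifold of dimension at most three. Such groups are coherent [S], whereas $F_2\times F_2$ is not. ∎

Let $N,N_1,\dots,N_j$ be computably given Riemannian 4-manifolds with $|\sec|\le1$ and diameter at most $D$, where $D$ is an integer. Let $d$ be another integer.

A **certificate** for $(N;N_1,\dots,N_j;D,d)$ consists of rationals
$$0<v<1,\qquad 0<\delta<Eve^{-3D},$$
and a subset $\mathcal C$ of $\mathcal N=\operatorname{Net}(D,v,\delta)\cup\{N\}$ containing $N$. We require, for every $P\in\mathcal C$:

- $\operatorname{vol}P>4v$ and $\operatorname{diam}P>d+2$;
- $d_{GH}(P,P')>\eta\,i(P)$ for every $P'\in(\mathcal N\setminus\mathcal C)\cup\{N_1,\dots,N_j\}$.

**Lemma 11.**

(a) *There is a search procedure that halts exactly when a certificate exists.*

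(b) *Suppose $\pi_1N$ contains $F_2\times F_2$ and has rank greater than $2^{C_2(d+3)}$. Suppose also that no $N_l$ is diffeomorphic to $N$. Then a certificate exists.*

(c) *Suppose a certificate exists and $N\in R_1(M)$. If $\operatorname{diam}N\le D'<D$, then the $D'$-basin of $N$ is compact, contains no $N_l$, and has $\operatorname{diam}\ge d$ everywhere.*

*Proof.* (a) Volumes, diameters and Gromov–Hausdorff distances can be computed to any accuracy. The inequality $\operatorname{inj}P<\rho$ holds exactly when some geodesic segment of length less than $\rho$ is not minimizing. This too can be verified by a finite computation. Search through all candidates in parallel.

(b) By Lemma 10, choose $v$ so that every metric on $N$ with $|\sec|\le3$ and $\operatorname{diam}\le D+2$ has volume greater than $4v$. Choose any allowed $\delta$. Let $\mathcal C$ consist of the members of $\mathcal N$ diffeomorphic to $N$. The diameter condition follows from (G4), and the separation condition from (G2).

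(c) Let $\mathcal U$ be the set of smooth $Q$ with $|\sec|\le1$, $\operatorname{diam}\le D$ and $\operatorname{vol}\ge v$ that lie within $\delta$ of some $P\in\mathcal C$. It contains $N$.

For such $Q$ and $P$, (G1) gives $\delta<\kappa\eta\,i(Q)/4$. By (G2) and the certificate,
$$\operatorname{vol}Q>2v,\qquad i(P)\ge\kappa\,i(Q),\qquad\operatorname{diam}Q>d .$$
Also $\delta<\eta\,i(P)$, so no $N_l$ belongs to $\mathcal U$.

Now let $Q'$ be smooth with $|\sec|\le1$, $\operatorname{diam}\le D$ and $d_{GH}(Q,Q')\le2r(Q)$. By (G1), $2r(Q)\le\kappa\eta\,i(Q)/2$. So (G2) gives $\operatorname{vol}Q'>v$, and $Q'$ lies within $\delta$ of some $P'\in\mathcal N$. Then
$$d_{GH}(P,P')<\kappa\eta\,i(Q)\le\eta\,i(P).$$
Hence $P'\in\mathcal C$ and $Q'\in\mathcal U$.

Any chain of jumps from $N$ at level $D'$ can be approximated by a chain of smooth metrics with steps of this kind, leaving smooth endpoints fixed. So the basin contains no $N_l$, and on it $\operatorname{vol}\ge2v$ and $\operatorname{diam}\ge d$.

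By Cheeger–Gromov compactness, each sequence in the basin has a subsequence converging in $R_1(M)$. Its limit is one jump from the late terms, so it lies in the basin. ∎

## 7. Proof of Theorem 1

For a program number $e$ and a binary string $\beta$ of length $n\ge1$, let
$$N_{e,\beta}=M\#n\Sigma_{1^e0\beta},$$
with the metric of Lemma 9. For an absolute integer $C_1$,
$$\operatorname{diam}N_{e,\beta}\le C_1\log_2(e+n+1)+C(M).\tag{8}$$
Compute an integer $D_{e,n}$ exceeding both the right side of (8) and $\Phi(2C_1n)$. Put
$$d_n=\lfloor(\log_2n)/C_2\rfloor-4 .$$

Order the strings of length $n$ lexicographically. Call $\beta$ *$e$-certified* if a certificate exists for
$$\bigl(N_{e,\beta};\ (N_{e,\beta'})_{\beta'<\beta};\ D_{e,n},\ d_n\bigr).$$
By Lemma 11(a) and Kleene's recursion theorem, there is an $e$ such that program $e$ halts on $\beta$ exactly when all $\beta'\le\beta$ of the same length are $e$-certified. Fix this $e$.

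**Program $e$ halts on every nonempty string.** Otherwise, let $\beta$ be the first string of some length $n$ on which it does not halt. For $\beta'<\beta$, the string $\beta'$ is $e$-certified, and $N_{e,\beta'}$ is diffeomorphic to $M$ by §4.

By (7) and Grushko's theorem, $\pi_1N_{e,\beta}$ contains $F_2\times F_2$ and has rank at least $\operatorname{rank}\pi_1M+n$. In particular, $N_{e,\beta}$ is not diffeomorphic to $M$. Since $n>2^{C_2(d_n+3)}$, Lemma 11(b) shows that $\beta$ is $e$-certified. So the program halts on $\beta$, a contradiction.

Consequently every $N_{e,\beta}$ is diffeomorphic to $M$, and every $\beta$ is $e$-certified.

For large $x$, take $n=2^{\lfloor x/(2C_1)\rfloor}$. By (8), all $2^n$ structures $N_{e,\beta}$ with $|\beta|=n$ have diameter at most $x$. Moreover $x\le2C_1n$, so $\Phi(x)<D_{e,n}$.

By Lemma 11(c), their $\Phi(x)$-basins are distinct and compact, and the minimum of diameter on each lies in $[d_n,x]$. For a suitable absolute $c>0$ and all large $x$,
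$$2^n\ge\exp\exp(cx)\qquad\text{and}\qquad d_n\ge cx .$$

Each basin is open in $\{\operatorname{diam}\le\Phi(x)\}$, and $x<\Phi(x)$. So a minimum point of diameter on one of these basins is a local minimum on $R_1(M)$. A path or chain of jumps in the sublevel set cannot leave its basin. This proves Theorem 1. ∎

**Remark.** When $\chi(M)\ne0$, the count is optimal up to the value of $c$. A structure of diameter at most $x$ is determined to accuracy $e^{-4x}$ by the rounded distance matrix of a net with $e^{O(x)}$ points. Thus at most $\exp\exp(O(x))$ basins meet $\{\operatorname{diam}\le x\}$.
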